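\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mcl}{\mathcal{L}}
\newcommand{\mck}{\mathcal{K}}
\newcommand{\rmO}{\mathrm{O}}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\mathrm{Re}\,}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\numberwithin{prop}{section}

\begin{document}
\begin{center}
{\Large\bfseries Global stability and selection of the critical front\\ in the Ginzburg-Landau equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every nonzero, complex-valued, steep initial condition in the Ginzburg-Landau equation converges to the critical invasion front, up to a constant phase. The front is located at $2t-(k+\frac32)\log t+x_\infty$ for an integer $k\ge0$, and the error is $\rmO(t^{-1/2})$. Bramson's value $k=0$ occurs for an open and dense set of data, while each $k\geq 1$ occurs for some compactly supported data. This settles the marginal stability conjecture for this equation. We also remove the smallness assumption from the stability theorem of Avery and Scheel: for perturbations of any size, both amplitude and phase decay with rate $t^{-3/2}$ in the region $x\ge ct$, for every $c>0$. The main tool is a frequency function in the leading edge, which provides the lower bounds usually obtained from a comparison principle.
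\end{abstract}

\section{Introduction}

The Ginzburg-Landau equation
\begin{equation}\label{GL}
A_t=A_{xx}+A-A|A|^2,\qquad A(x,t)\in\C,\quad x\in\R,
\end{equation}
governs the amplitude of patterns just past a Turing instability. Disturbances of the unstable state $A=0$ spread, and the \emph{marginal stability conjecture} predicts that they do so in the form of the slowest monotone traveling wave. This is the \emph{critical front} $q_*(x-2t)$, where
\[
q_*''+2q_*'+q_*-q_*^3=0,\qquad q_*(-\infty)=1,\quad q_*(\infty)=0,\quad q_*'<0 .
\]
We fix its translate by requiring $q_*(x)\sim xe^{-x}$ as $x\to\infty$. For nonnegative data the prediction is classical, and the front lags behind $2t$ by $\frac32\log t$ \cite{AW,Bramson,HNRR,NRR1}. The proofs depend on positivity and order, which are lost for complex data.

In the complex case, stability of $q_*$ against small perturbations is due to Bricmont and Kupiainen \cite{BK} and to Eckmann and Wayne \cite{EW}. Avery and Scheel \cite{ASGL} sharpened these results: small localized perturbations decay with rate $t^{-3/2}$ in the amplitude and $t^{-1/2}$ in the phase. Such perturbations preserve the tail of $q_*$, so data that vanish on a half-line are excluded. For pulled fronts without a comparison principle, selection from open classes of steep data near the front was proved in \cite{ASsel,Avery}, assuming an exponentially stable wake. Gauge symmetry rules out that assumption in \eqref{GL}. With a diffusively stable wake, stability of pulled fronts \cite{ACRS} and selection of pushed fronts \cite{ACR} are known in the FitzHugh-Nagumo system. For \eqref{GL} itself, the survey \cite[\S1.2]{AHS} lists convergence of most complex step-like data to a rotated critical front as a conjecture.

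Our first result is a global version of the main theorem of \cite{ASGL}. We write $x_+=\max(x,0)$.

\begin{thm}\label{t:stab}
Let $A_0\in L^\infty(\R,\C)$ satisfy $I:=\int_\R(1+x_+)e^x|A_0-q_*|\,dx<\infty$. Then the solution of \eqref{GL} with initial data $A_0$ satisfies
\begin{equation}\label{stab1}
|A(x+2t,t)-q_*(x)|\le C_0\,I\,t^{-3/2}(1+x_+)e^{-x},\qquad x\in\R,\ t>0,
\end{equation}
with a universal constant $C_0$. Moreover, for each $c>0$ there is a constant $C$ such that
\begin{equation}\label{stab2}
\sup_{x\ge ct}\left|\frac{A(x,t)}{q_*(x-2t)}-1\right|\le Ct^{-3/2},\qquad t\ge1 .
\end{equation}
\end{thm}

The perturbations treated in the nonlinear argument of \cite[\S5]{ASGL} have $I<\infty$. Theorem \ref{t:stab} needs no smallness and no localization in the wake, and it gives the rate $t^{-3/2}$ for the phase as well as the amplitude. This rate is attained already by real perturbations \cite{Gallay,ASSIMA}. The small-data estimates in \cite{ASGL} also cover the region $x<ct$. For large data this is impossible, since odd initial data give $A(0,t)\equiv0$.

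Our main result concerns \emph{steep} data. Fix any $\eps\in(0,1]$ and let $X$ be the space of complex-valued functions with finite norm
\[
\|A_0\|_X=\|(1+e^{(1+\eps)x})A_0\|_{L^\infty}.
\]
It contains all bounded functions that vanish for large positive $x$. For integers $k\geq 0$, define $G_k$ by requiring that $yG_k(y)$ be a multiple of $\partial_y^{2k+1}e^{-y^2/4}$ and that $G_k(0)=1$. For instance, $G_0=e^{-y^2/4}$ and $G_1=(1-y^2/6)e^{-y^2/4}$. The function $G_k$ is even, changes sign exactly $k$ times on $y>0$, and solves
\begin{equation}\label{Gk}
G''+\Big(\frac2y+\frac y2\Big)G'+\Big(k+\frac32\Big)G=0 .
\end{equation}

\begin{thm}\label{t:sel}
For every $A_0\in X\setminus\{0\}$ there exist an integer $k=k(A_0)\ge0$ and $x_\infty,\theta\in\R$ such that the following holds with
\[
\sigma(t)=2t-\Big(k+\frac32\Big)\log t+x_\infty .
\]
For each $c>0$ there is a constant $C$ such that, for $t\ge1$,
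\begin{equation}\label{sel}
\sup_{x\ge ct}\left|\frac{A(x,t)}{e^{i\theta}q_*(x-\sigma(t))}-G_k\Big(\frac{(x-\sigma(t))_+}{\sqrt t}\Big)\right|\le Ct^{-1/2}.
\end{equation}
In particular, $\sup_{x\ge ct}|A(x,t)-e^{i\theta}q_*(x-\sigma(t))|\le Ct^{-1/2}$.
\end{thm}

For compactly supported data, Theorem \ref{t:sel} applies to $A_0(-x)$ as well, and so describes the solution on all of $|x|\ge ct$. We call $k(A_0)$ the \emph{index} of $A_0$. The next result shows that the classical delay is generic but not universal.

\begin{thm}\label{t:index}
\begin{enumerate}
\item[(i)] The index is upper semicontinuous on $X\setminus\{0\}$, and the data of index $0$ form an open and dense subset of $X$.
\item[(ii)] If $\Re(e^{-i\vartheta}A_0)$ is nonnegative and not identically zero for some $\vartheta\in\R$, then $k(A_0)=0$.
\item[(iii)] For every $k\ge0$ there are real-valued $A_0\in C_c^\infty(\R)$ of arbitrarily small norm with $k(A_0)=k$.
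\end{enumerate}
\end{thm}

The self-similar equation \eqref{Gk} appears, in equivalent forms, in the formal asymptotics of \cite{BD,EvS}, where the nodeless solution is the one retained. The error $t^{-1/2}$ in \eqref{sel} is the size of the first correction to the front position predicted in \cite{EvS} and proved for the Fisher-KPP equation in \cite{NRR2}. Our proofs use the gradient structure of \eqref{GL}, and we make no claims about complex coefficients or the Swift-Hohenberg equation.

\subsection{Preliminaries}

\noindent\textbf{Choice of coordinates and general approach.} In the leading edge we work with $w(x,t)=e^xA(x+2t,t)$, which solves a heat equation with absorption,
\begin{equation}\label{w}
w_t=w_{xx}-Vw,\qquad V=e^{-2x}|w|^2=|A(x+2t,t)|^2 .
\end{equation}
The front becomes the equilibrium $h=e^xq_*$, with $h''=q_*^2h$. The standard asymptotics of $q_*$ give a constant $a$ such that
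\begin{equation}\label{asym}
|h-x-a|+|h'-1|\le Ce^{-x}\quad(x\ge0),\qquad |1-q_*|+|q_*'|\le Ce^{(\sqrt3-1)x}\quad(x\le0).
\end{equation}
Since the cubic term is a monotone map on $\C$, the distance between two solutions of \eqref{w} is a subsolution of a scalar equation. This supplies upper bounds. As in \cite{HNRR,NRR1}, the absorption acts like a Dirichlet condition on the diffusive scale, so one expects $w$ to follow one of the Dirichlet modes $t^{-k-1}yG_k(y)$, $y=x/\sqrt t$.

The difficulty is to show that cancellations cannot remove all of these modes. We do so with Dirichlet quotients, a tool from unique continuation \cite{AN,Ghidaglia}. The Gaussian-weighted quotient is modeled on \cite{Poon,EKPV}. The absorption is not a small perturbation, but with suitably placed weights it enters the derivative of the quotient with a favorable sign. In the wake we use localized energies in the spirit of \cite{GS,Risler}.

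\medskip
\noindent\textbf{Outline of the paper.} Section \ref{s:diff} contains the upper bounds. Section \ref{s:wake} extends estimates from the interface into the wake and proves Theorem \ref{t:stab}. Section \ref{s:edge} identifies the dominant mode in the leading edge. We match this mode with the front in Section \ref{s:sel}, proving Theorem \ref{t:sel}, and we prove Theorem \ref{t:index} in Section \ref{s:index}.

\medskip
\noindent\textbf{Additional notation.} We write $a\cdot b=\Re(a\bar b)$, $\langle u,v\rangle=\int u\cdot v$, and $\|u\|$ for the $L^2$ norm. We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$, and set $\zeta(x)=x\chi(x)$.

Solutions with bounded data are global, satisfy $|A|\le\max(1,\|A_0\|_{L^\infty})$, and have bounded derivatives of every order for $t\ge t_0>0$. Hence $w$, and the difference of any two bounded solutions, solve linear parabolic systems with smooth bounded coefficients. By \emph{interior estimates} we mean the usual local bounds on solutions of such systems and on their derivatives.

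\section{Estimates on differences of solutions}\label{s:diff}

\begin{lemma}\label{l:kato}
Let $w$ solve \eqref{w}, and let $\tilde w_t-\tilde w_{xx}+e^{-2x}|\tilde w|^2\tilde w=\mathcal R$. Then $Z=|w-\tilde w|$ satisfies, in the weak sense,
\[
Z_t\le Z_{xx}-\tfrac12e^{-2x}\big(|w|^2+|\tilde w|^2\big)Z+|\mathcal R| .
\]
\end{lemma}
\begin{proof}
Combine Kato's inequality $|u|_t-|u|_{xx}\le\frac{u}{|u|}\cdot(u_t-u_{xx})$ with the identity
\[
(|a|^2a-|b|^2b)\cdot(a-b)=\tfrac12(|a|^2+|b|^2)|a-b|^2+\tfrac12(|a|^2-|b|^2)^2 .\qedhere
\]
\end{proof}

If $A_0\in X$, then $|w(x,0)|\le\|A_0\|_Xe^{-\eps|x|}$. Comparing $|w|$ with $e^{\mu^2t\pm\mu x}$ and using interior estimates, we find
\begin{equation}\label{up}
|w|+|w_x|+|w_{xx}|\le C\min\big(e^x,\,e^{\mu^2t-\mu|x|}\big),\qquad 0\le\mu\le\eps,\quad t\ge1,
\end{equation}
uniformly on bounded subsets of $X$. The bound on $w$ holds for all $t\geq 0$, and those on derivatives hold for $0<t<1$ with $t$-dependent constants. The choices $\mu=0$ and $\mu=|x|/2t$ give
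\begin{equation}\label{gauss}
V\le C\min(1,e^{-2x}),\qquad |w|+|w_x|\le Ce^{-x^2/4t}\quad\text{for }|x|\le2\eps t,\ t\geq 1 .
\end{equation}
The same argument applied to differences shows that $w(\cdot,t)\in H^1$ depends continuously on $A_0\in X$ for each $t>0$.

The following linear estimate is an instance of Nash's method \cite{Nash}.

\begin{lemma}\label{l:nash}
Let $S(t)$ be the semigroup generated by $\partial_{xx}-\frac12q_*^2$, and let $\rho=1+x_+$. Then $|S(t)f|\le Ct^{-3/2}\rho\,\|\rho f\|_{L^1}$ for all $t>0$.
\end{lemma}
\begin{proof}
We may take $f\ge0$ with $\|\rho f\|_{L^1}=1$. For large $K$, the function $K+\zeta$ is comparable to $\rho$ and satisfies $(K+\zeta)''\le\frac12q_*^2(K+\zeta)$. Hence $\|\rho S(t)f\|_{L^1}\le C$.

Let $\mathcal E(g)=\int g_x^2+\frac12q_*^2g^2$ and $R\ge1$. Since $\mathcal E(g)$ controls $\|g\|^2_{H^1(-\infty,0)}$, we have $\int_{-\infty}^Rg^2\le CR^2\mathcal E(g)$. Adding Poincar\'e's inequalities on the intervals $[jR,(j+1)R]$, $j\ge1$, gives
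\[
\|g\|^2\le C_1R^2\mathcal E(g)+R^{-3}\|\rho g\|_{L^1}^2 .
\]
Set $Y=\|S(t)f\|^2$ and choose $R^2=t/C_1$. Then $Y'=-2\mathcal E\le-2Y/t+Ct^{-5/2}$ for $t\ge C_1$. For $t\le C_1$, the free heat kernel gives $Y\le Ct^{-1/2}$. Therefore $Y\le Ct^{-3/2}$ for all $t>0$. Composing this bound for $S(t/2)$ with its dual proves the lemma.
\end{proof}

\section{Estimates in the wake --- proof of Theorem \ref{t:stab}}\label{s:wake}

The next proposition serves for both Theorem \ref{t:stab} and Theorem \ref{t:sel}.

\begin{prop}\label{p:wake}
Let $A$ be a bounded solution of \eqref{GL} and let $\sigma(t)=2t-p\log t+x_\infty$ with $p\ge0$. Suppose that
\begin{equation}\label{wakehyp}
|A(\sigma(t)+\xi,t)-q_*(\xi)|\le Ct^{-\gamma}e^{-\nu\xi}\qquad\text{for }\xi\le0\text{ and large }t,
\end{equation}
where either $(\gamma,\nu)=(\frac12,\frac13)$, or $(\gamma,\nu)=(\frac32,1)$ and $p=0$. Then for each $c>0$ we have $|A(x,t)-q_*(x-\sigma(t))|\le Ct^{-\gamma}$ for $ct\le x\le\sigma(t)$ and large $t$.
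\end{prop}
\begin{proof}
We may assume $c<1/4$. Write $\bar q=q_*(x-\sigma(t))$. Given a large time $t_1$, set $t_0=ct_1/4$, so that $\sigma(t_0)\le ct_1/2+C$.

\emph{Step 1: the energy density tends to zero.} Let $\Xi(t)=\sigma(t)-\frac12\log t$. By \eqref{wakehyp} and \eqref{asym}, $|A-1|\le Ct^{-1/3}$ within bounded distance of $x=\Xi(t)$. By interior estimates, $A_x$ and $A_t$ obey the same bound there. The density $\mathsf e=\frac12|A_x|^2+\frac14(1-|A|^2)^2$ satisfies $\mathsf e_t=(A_x\cdot A_t)_x-|A_t|^2$. Fix $x_1\in[ct_1,\Xi(t_1)]$ and set
\[
g(x)=e^{-|x-x_1|/\sqrt{t_1}},\qquad E(t)=\int_{-\infty}^{\Xi(t)}g\,\mathsf e\,dx .
\]
Since $-g'A_x\cdot A_t-g|A_t|^2\le g\mathsf e/(2t_1)$, we have
\[
E'\le\frac{E}{2t_1}+Ct_1^{-2/3}g(\Xi(t)),\qquad t_0\le t\le t_1 .
\]
Also $E(t_0)\le C\sqrt{t_1}e^{-c\sqrt{t_1}/2}$, and $\int_{t_0}^{t_1} g(\Xi(t))\,dt\le C\sqrt{t_1}$ because $\Xi'\ge1$. Hence $E(t_1)\le Ct_1^{-1/6}$. As $\mathsf e$ is uniformly Lipschitz, $\mathsf e\to0$ uniformly on $ct\le x\le\Xi(t)$.

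On $\Xi(t)\le x\le\sigma(t)$, hypothesis \eqref{wakehyp} gives $A-\bar q\to0$ uniformly, and the same follows for the derivative by interpolation. We can therefore write $A=re^{i\phi}$ on $ct\le x\le\sigma(t)$ for large $t$, with $\phi$ small near $x=\sigma(t)$ and $|\phi|\le Ct$ throughout. Moreover, for a large fixed $\ell$ and large $t$,
\[
r,\ \bar q\ge\tfrac9{10},\qquad |2r_x/r|\le c/4\qquad\text{on }ct\le x\le\sigma(t)-\ell .
\]

\emph{Step 2: the phase.} We have $\phi_t=\phi_{xx}+2(r_x/r)\phi_x$, and $|\phi|\le Ct^{-\gamma}$ for $\sigma(t)-\ell\le x\le\sigma(t)$. On the region $t_0\le t\le t_1$, $ct\le x\le\sigma(t)-\ell$, the function
\begin{equation}\label{wakebar}
Kt_1^{-\gamma}+Kt_1\exp\Big(-\frac c4\Big(x-ct_1-\frac c2t\Big)\Big)
\end{equation}
is a supersolution. For large $K$, independent of $t_1$, it dominates $|\phi|$ on the parabolic boundary, since the initial and left boundaries lie in $x\le ct_1$. Evaluating at $t=t_1$ gives $|\phi|\le Ct^{-\gamma}$ for $2ct\le x\le\sigma(t)$. Interior estimates then give $|\phi_x|\le Ct^{-\gamma}$ for $3ct\le x\le\sigma(t)-\ell$.

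\emph{Step 3: the amplitude.} The difference $d=r-\bar q$ solves
\[
d_t=d_{xx}-(r^2+r\bar q+\bar q^2-1)d-r\phi_x^2-\frac pt\bar q_x .
\]
For $3ct\le x\le\sigma(t)-\ell$, the damping coefficient is at least $1$ and the forcing is $\rmO(t^{-\gamma})$. The barrier \eqref{wakebar}, with $3c$ in place of $c$, gives $|d|\le Ct^{-\gamma}$ for $6ct\le x\le\sigma(t)$. Since $c$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stab}]
Lemma \ref{l:kato} with $\tilde w=h$ gives $|w(t)-h|\le S(t)|w(0)-h|$, so \eqref{stab1} follows from Lemma \ref{l:nash}. Since $q_*$ is comparable to $(1+x)e^{-x}$ on $x\ge0$, this proves \eqref{stab2} for $x\ge2t$. Proposition \ref{p:wake} with $(\gamma,\nu,p)=(\frac32,1,0)$ covers $ct\le x\le2t$.
\end{proof}

\section{Lower bounds in the leading edge}\label{s:edge}

Throughout this section $A_0$ belongs to a compact set $\mck\subset X\setminus\{0\}$. Uniformity over $\mck$ is needed only in Section \ref{s:index}.

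\subsection{Excluding exponential decay}

For $|\mu|\le\eps/2$, let $u=e^{\mu x}w$ and $B=-u_{xx}+Vu$, so that $u_t=-B-2\mu u_x+\mu^2u$ and $V=e^{-2(1+\mu)x}|u|^2$. Define
\[
H=\|u\|^2,\qquad Q=\frac1{2H}\int V|u|^2,\qquad N=\frac{\|u_x\|^2}{H}+Q,\qquad D=N+Q .
\]
Then $\langle B,u\rangle=DH$ and $N\le D\le2N$. Let $\Sigma^2=\frac14\partial_\mu^2\log H$, which is the variance of the probability density $|u|^2/H$. We add a subscript $\mu$ when needed.

\begin{lemma}\label{l:quot}
For $0\le\mu\le\eps/2$ and all $t>0$ we have $H>0$ and
\[
(\log H)'=2\mu^2-2D,\qquad(\log N)'\le-\min\Big(\frac N2,\frac1{128\Sigma^2}\Big).
\]
\end{lemma}
\begin{proof}
We have $H>0$ for small $t$. While $H>0$, the first identity is immediate. Put $R^2=\|B-Du\|^2/H=\|B\|^2/H-D^2$. From $(NH)'=2\langle B,u_t\rangle$ and $\langle B,u_x\rangle=(1+\mu)QH$ we obtain
\begin{equation}\label{Nmu}
N'=-2R^2-2DQ-(4\mu+2\mu^2)Q\le-2R^2-2DQ .
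\end{equation}
Thus $N$ is nonincreasing, and $(\log H)'\ge-4N$ shows that $H$ never vanishes.

Next, following Kato's argument against positive eigenvalues \cite{Kato}, consider $F=|u_x|^2+D|u|^2-\frac12V|u|^2$. It tends to zero as $x\to\infty$, and
\[
F_x=-2u_x\cdot(B-Du)+(1+\mu)V|u|^2 .
\]
Integrating from $x$ to $\infty$ gives $F\le2\sqrt NRH$ everywhere. By Chebyshev's inequality, some interval of length $4\Sigma$ carries at least three quarters of the mass of $|u|^2$. Integrating $F$ over this interval yields $\frac34D-Q\le8\Sigma\sqrt NR$. So either $Q\ge N/4$ or $R^2\ge N/(256\Sigma^2)$, and \eqref{Nmu} gives the claim.
\end{proof}

\begin{prop}\label{p:subexp}
We have $t^{-1}\log\|w(t)\|\to0$ as $t\to\infty$, uniformly for $A_0\in\mck$.
\end{prop}
\begin{proof}
It suffices to show that $N_0(t)\to0$ for each $A_0$. Indeed, this convergence is then uniform on $\mck$ by Dini's theorem, and $-4N_0\le(\log H_0)'\le0$.

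Suppose that $N_0(t)$ decreases to $\kappa>0$, so that $H_0\le Ce^{-2\kappa t}$. Let $t\geq 1$. The function $\mu\mapsto\log H_\mu$ is convex, and it is bounded above by $Ct$ on $|\mu|\le\eps/2$ by \eqref{up}. Hence $H_\mu\le Ce^{-\kappa t}$ for $0\le\mu\le\mu_1$, where $\mu_1\in(0,\eps/4)$ is small. Since $(\log H_\mu)'\ge-4N_\mu$ and $N_\mu$ is nonincreasing, we get $N_\mu\ge\kappa/4$ for all $t$. Integrating the inequality of Lemma \ref{l:quot} now gives
\begin{equation}\label{contra}
\int_1^\infty\frac{dt}{1+\Sigma_\mu^2}\le C\qquad\text{uniformly for }0\le\mu\le\mu_1 .
\end{equation}
On the other hand, $\log H_0\ge-Ct$, so convexity gives $|\log H_\mu|\le Ct$ on $|\mu|\le\eps/2$ and $|\partial_\mu\log H_\mu|\le Ct$ on $|\mu|\le\eps/4$. Thus $\int_0^{\mu_1}\Sigma_\mu^2\,d\mu\le Ct$. By the Cauchy-Schwarz inequality, $\int_0^{\mu_1}(1+\Sigma_\mu^2)^{-1}d\mu\ge1/(Ct)$. This is not integrable in $t$, which contradicts \eqref{contra}.
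\end{proof}

\subsection{An algebraic lower bound}

We now pass to self-similar variables whose origin recedes logarithmically and stays well behind the interface. Let $\delta=\eps^2/200$, let $T$ be large, and put $L=\delta T$. For $t\ge T$ define
\[
\tau=\log(t/T),\qquad m=L(2+\tau),\qquad z=x+m,\qquad y=\frac z{\sqrt t},\qquad b=\frac L{\sqrt t}=\sqrt{\delta L}\,e^{-\tau/2}.
\]
Note that $L(1+\tau)\le\delta t$ and $m\le2\delta t$. From now on, $u$ denotes the function
\[
u(y,\tau)=e^{y^2/8+b^2/4}\,\chi_1w,\qquad\chi_1=\chi(z-L)\chi(\eps t-x).
\]
It is smooth and compactly supported in $y>0$. A direct computation gives
\begin{equation}\label{u}
u_\tau=u_{yy}-\Omega u-Pu-bu_y+f,\qquad\Omega=\frac{(y-2b)^2}{16}+\frac14,
\end{equation}
where
\begin{gather*}
P=t\chi_1^2V=\Gamma|u|^2,\qquad\Gamma=t\,e^{-2x-y^2/4-b^2/2},\\
f=t\,e^{y^2/8+b^2/4}\big[(\partial_t\chi_1-\partial_x^2\chi_1)w-2\partial_x\chi_1w_x+(\chi_1^3-\chi_1)Vw\big].
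\end{gather*}
With norms now taken in $y$ and primes denoting $\partial_\tau$, we redefine
\[
H=\|u\|^2,\qquad Q=\frac1{2H}\int P|u|^2,\qquad N=\frac1H\int\big(|u_y|^2+\Omega|u|^2\big)+Q,\qquad\beta=\frac{\|f\|}{\|u\|}.
\]

\begin{lemma}\label{l:freq}
Let $L\ge2$. Whenever $H>0$ and $\beta\le1/4$, we have
\begin{equation}\label{freq}
-2N-\beta\le(\log\|u\|)'\le-N+\beta,\qquad(\sqrt N)'\le\beta+\frac b2 .
\end{equation}
\end{lemma}
\begin{proof}
Set $B=-u_{yy}+\Omega u+Pu$, $D=N+Q$ and $R^2=\|B-Du\|^2/H$. Then $H'=-2DH+2\langle u,f\rangle$, which gives the first claim. Integrating the drift term by parts, we find
\[
(NH)'=-2\|B\|^2+2\langle B,f\rangle+\int(\Omega_\tau+b\Omega_y)|u|^2+\frac12\int(\Gamma_\tau+b\Gamma_y)|u|^4 .
\]
Using $b'=-b/2$ and $(\partial_\tau+b\partial_y)x=z/2$, we compute
\[
\Omega_\tau+b\Omega_y=\frac{b(y-2b)}4\le b\sqrt\Omega,\qquad(\partial_\tau+b\partial_y)\log\Gamma=1+\frac{b^2}2-z-\frac{by}2 .
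\]
The last expression is nonpositive on the support of $u$, where $z\ge L\ge1+b^2/2$. Therefore
\[
N'\le-2R^2-2DQ+\frac2H\langle B-Du+Qu,f\rangle+b\sqrt N\le\frac{\beta^2}2-2Q(D-\beta)+b\sqrt N .
\]
Since $D\ge N\ge1/4\ge\beta$, the second claim follows.
\end{proof}

\begin{prop}\label{p:alg}
For $T$ sufficiently large, all $A_0\in\mck$ and all $\tau\ge1$,
\[
N\le16\delta L,\qquad\|u\|\ge e^{-L(1+\tau)/6},\qquad\beta\le\tfrac14e^{-\tau}.
\]
\end{prop}
\begin{proof}
Constants in this proof are independent of $T$ and of $A_0\in\mck$.

The forcing $f$ is supported in two strips. On $L\le z\le L+1$, we have $|w|+|w_x|\le Ce^{-L(1+\tau)}$ by \eqref{up}, and $y^2/8+b^2/4\le\delta L$. On $\eps t-1\le x\le\eps t$, we have $|w|+|w_x|\le Ce^{-\eps^2t/4}$ by \eqref{gauss}, and $y^2/8+b^2/4\le\eps^2t/7$. Since $\eps^2t/10\ge L(1+\tau)$, we conclude for large $T$ that
\begin{equation}\label{f}
\|f\|\le Ct\,e^{-(1-\delta)L(1+\tau)}\le e^{-L(1+\tau)/2},\qquad\tau\ge0 .
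\end{equation}

Next let $0\le\tau\le1$. From \eqref{gauss} and $z^2\le2x^2+2m^2$ we get $|u|\le Ce^{m^2/4t+b^2/4}\le Ce^{5\delta L/2}$, and the support of $u$ has length at most $2\sqrt t$. In the other direction, $\|u\|\ge t^{-1/4}\|\chi_1w\|_{L^2(dx)}$. Here $\|(1-\chi_1)w\|_{L^2(dx)}\le Ce^{-L}$ by \eqref{up}, while $\|w\|_{L^2(dx)}\ge e^{-\delta L/2}$ for large $T$ by Proposition \ref{p:subexp}. Hence
\[
-\delta L\le\log\|u\|\le3\delta L,\qquad0\le\tau\le1 .
\]
Together with \eqref{f}, this shows that
\begin{equation}\label{boot}
\beta<e^{-L(1+\tau)/4}
\end{equation}
on $[0,1]$. By \eqref{freq}, $\int_0^1N\,d\tau\le4\delta L+1$, so $N(\tau_0)\le5\delta L$ for some $\tau_0\in[0,1]$.

For $\tau\ge\tau_0$, and as long as \eqref{boot} persists, \eqref{freq} gives
\[
\sqrt N\le\sqrt{5\delta L}+1+\frac12\int_0^\infty b\,d\tau\le4\sqrt{\delta L},\qquad\log\|u\|\ge-32\delta L(1+\tau)\ge-\frac L6(1+\tau).
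\]
By \eqref{f}, it follows that $\beta\le e^{-L(1+\tau)/3}$, which improves on \eqref{boot}. So \eqref{boot} and the above bounds hold for all $\tau\ge\tau_0$.
\end{proof}

\subsection{The dominant mode}

We fix $T$ as in Proposition \ref{p:alg} and allow constants to depend on it. Let
\[
\mcl=-\partial_y^2+\frac{y^2}{16}+\frac14
\]
on $L^2(0,\infty)$, with a Dirichlet condition at $y=0$. Its eigenfunctions are the odd Hermite functions $\Phi_j=ye^{y^2/8}G_j$, with eigenvalues $j+1$, $j\ge0$. Let $a_j=\int u\,\Phi_j/\|\Phi_j\|\in\C$. The bound on $N$ gives, uniformly on $\mck$ and for $\tau\ge1$,
\begin{equation}\label{form}
\|u_y\|+\|yu\|\le C\|u\|,\qquad\sum_j(j+1)|a_j|^2=\langle\mcl u,u\rangle\le(N+Cb)\|u\|^2\le C\|u\|^2 .
\end{equation}

\begin{prop}\label{p:mode}
For each $A_0\in\mck$ there exist an integer $k$ with $0\le k\le L/6-1$ and $\alpha\in\C\setminus\{0\}$ such that $t^{k+1}u\to\alpha\Phi_k$ in $L^2(0,\infty)$.
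\end{prop}
\begin{proof}
Write \eqref{u} as $u_\tau+\mcl u=-Pu-bu_y+\frac b4(y-b)u+f$. The last three terms have norm at most $Ce^{-\tau/2}\|u\|$. For the first, \eqref{gauss} and $|\Phi_j|\le C_jy$ give
\[
\int P\Phi_j^2\,dy\le C_jt^{-1/2}\int_0^\infty z^2\min\big(1,e^{-2(z-m)}\big)dz\le C_jt^{-1/2}m^3 .
\]
Since $\int P|u|^2\le2N\|u\|^2$, the Cauchy-Schwarz inequality yields
\begin{equation}\label{aj}
|a_j'+(j+1)a_j|\le C_je^{-\tau/5}\|u\| .
\end{equation}
By \eqref{form}, there is a fixed $J$ with $\|u\|^2\le2\sum_{j\le J}|a_j|^2$.

By \eqref{freq} and Proposition \ref{p:alg}, $\|u\|$ is bounded, and there is a largest $\lambda\in\frac16\mathbb Z$ with $\|u\|=\rmO(e^{-\lambda\tau})$. It satisfies $\lambda\le L/6$. Integrating \eqref{aj} gives
\[
a_j=c_je^{-(j+1)\tau}+\rmO\big(e^{-(\lambda+1/5)\tau}\big),
\]
where necessarily $c_j=0$ if $j+1<\lambda$. Thus $a_j=\rmO(e^{-(\lambda+1/6)\tau})$ unless $j+1=\lambda$ and $c_j\ne0$. By maximality of $\lambda$, this exception must occur for some $j=k\le J$. Each coefficient of $t^{k+1}u$ therefore converges, and only the $k$th limit is nonzero. The tails $\sum_{j>n}|t^{k+1}a_j|^2$ are $\rmO(1/n)$ by \eqref{form}, so the convergence holds in $L^2$.
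\end{proof}

\section{Front selection --- proof of Theorem \ref{t:sel}}\label{s:sel}

Let $k$ and $\alpha=e^{x_\infty+i\theta}$ be given by Proposition \ref{p:mode}. By gauge invariance we may assume $\theta=0$. All estimates in this section are for large $t$. Set
\[
p=k+\tfrac32,\qquad s(t)=x_\infty-p\log t,\qquad W(\xi,t)=e^{-s}w(\xi+s,t)=e^\xi A(\sigma(t)+\xi,t).
\]
Then
\begin{equation}\label{W}
W_t=W_{\xi\xi}+\frac pt(W-W_\xi)-e^{-2\xi}|W|^2W .
\end{equation}
We recenter the self-similar variable at the front, writing now $y=\xi/\sqrt t$, and define
\[
W_*=h(\xi)G_k(y_+),\qquad U(y,\tau)=t^{-1/2}e^{y^2/8}\chi(\xi)\chi(\eps t/2-\xi)W .
\]
Since $p<L$, the shift $z-\xi=m+s$ tends to $+\infty$, and it is $\rmO(\log t)$. Hence the Gaussian weight in $U$ is smaller than the one in $u$, and $\chi_1=1$ on the support of $U$. Proposition \ref{p:mode} therefore gives
\begin{equation}\label{U0}
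\|U\|\le C,\qquad U\to\Phi_k\quad\text{in }L^2_{\rm loc}(0,\infty).
\end{equation}
The following lemma converts estimates on the diffusive scale into estimates at the interface. We will apply it twice.

\begin{lemma}\label{l:match}
Let $\gamma\in\{0,\frac12\}$ and suppose that $\|U-\Phi_k\|\le Ct^{-\gamma}$. Then
\[
|W-W_*|\le Ct^{-\gamma}\begin{cases}1+\xi,&\xi\ge0,\\ e^{2\xi/3},&\xi\le0.\end{cases}
\]
\end{lemma}
\begin{proof}
Let $\eta=1/(8(p+1))$ and write $G=G_k$.

\emph{Step 1: the outer region.} The function $E=W-\xi G(y)$ satisfies
\[
E_t-E_{\xi\xi}-\frac pt(E-E_\xi)=-e^{-2\xi}|W|^2W-\frac pt\partial_\xi(\xi G).
\]
Since $|W|\le Ct^p$, the right-hand side is $\rmO(1/t)$ for $\xi\ge\eta\sqrt t/4$. We also have $\int_1^\infty|E|^2d\xi\le Ct^{3/2-2\gamma}$, by the hypothesis for $\xi\le\eps t/2-1$ and by \eqref{up} beyond that point. Interior estimates on parabolic cylinders of radius comparable to $\sqrt t$ give $|E|\le Ct^{1/2-\gamma}$ for $\xi\ge\eta\sqrt t$. As $h-\xi$ is bounded there,
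\begin{equation}\label{outer}
|W-W_*|\le Ct^{1/2-\gamma},\qquad\xi\ge\eta\sqrt t .
\end{equation}

\emph{Step 2: the residual.} The function $W_*$ is $C^1$ across $\xi=0$. By \eqref{Gk} and $h''=q_*^2h$, its residual in \eqref{W} is
\[
\mathcal R=\frac2t\frac{G'}y(h-\xi h')+\frac pt\Big(h'G+\frac h{\sqrt t}G'\Big)+q_*^2hG(G^2-1)\qquad\text{for }\xi>0,
\]
and $\mathcal R=\frac pte^\xi q_*'$ for $\xi<0$. Using \eqref{asym} and $G^2-1=\rmO(\xi^2/t)$, we get $|\mathcal R|\le Ct^{-1}\min(1,e^\xi)$. Choose $\xi_0<0$ so that $\frac12q_*^2\ge0.47$ on $\xi\le\xi_0$. By Lemma \ref{l:kato}, $Z=|W-W_*|$ satisfies
\[
\mathcal PZ\le\frac Ct\min(1,e^\xi),\qquad\mathcal P=\partial_t-\partial_\xi^2+\frac pt(\partial_\xi-1)+0.47\cdot1_{\{\xi<\xi_0\}} .
\]

\emph{Step 3: a barrier.} With $r=\xi-\xi_0$, let
\[
\Theta=e^{2r/3}\quad(r\le0),\qquad\Theta=1+\frac r2-\frac{r^2}{8\eta\sqrt t}\quad(0\le r\le2\eta\sqrt t).
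\]
The corner at $r=0$ is concave. For $r>0$ we have $\Theta_t\ge0$, $\Theta_\xi\ge0$ and $1+r/4\le\Theta\le1+\eta\sqrt t$, so
\[
\mathcal P(t^{-\gamma}\Theta)\ge t^{-\gamma}\Big(\frac1{4\eta\sqrt t}-\frac{(p+1)(1+\eta\sqrt t)}t\Big)\ge t^{-\gamma-1/2}\ge\frac1t .
\]
For $r<0$ we have
\[
\mathcal P(t^{-\gamma}\Theta)\ge t^{-\gamma}\Big(0.47-\frac49-\frac{p+1}t\Big)\Theta\ge\frac{t^{-\gamma}\Theta}{50}.
\]
For large $K$, the function $Kt^{-\gamma}\Theta$ dominates $Z$ at $r=2\eta\sqrt t$ by \eqref{outer}. It also does so at a fixed large initial time and as $\xi\to-\infty$, because $Z\le Ce^\xi$. The maximum principle gives $Z\le Kt^{-\gamma}\Theta$ for $r\le2\eta\sqrt t$. Together with \eqref{outer}, this proves the lemma.
\end{proof}

\begin{lemma}\label{l:rate}
We have $\|U-\Phi_k\|\le Ct^{-1/2}$.
\end{lemma}
\begin{proof}
By \eqref{U0}, Lemma \ref{l:match} applies with $\gamma=0$. Thus $|W|\le C(1+\xi)$ for $\xi\ge0$, and $W_\xi$ is bounded on $[0,1]$ by interior estimates. From \eqref{W},
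\[
U_\tau+(\mcl-k-1)U=g:=-pt^{-1/2}\Big(U_y-\frac y4U\Big)+t^{1/2}e^{y^2/8}F,
\]
where $F$ consists of the cubic term, multiplied by the cutoffs, and the commutators with the cutoffs. The cubic term and the commutator on $[0,1]$ are $\rmO(e^{-\xi})$, and $y^2/8\le\eps\xi/16$ on their support. By \eqref{gauss}, the commutator near $\xi=\eps t/2$ is at most $e^{-\eps^2t/16+\rmO(\log t)}$, while $y^2/8\le\eps^2t/32$ there. Hence $e^{y^2/8}|F|\le Ce^{-\eps\xi/20}$, and so
\[
\int_0^\infty y\,t^{1/2}e^{y^2/8}|F|\,dy\le Ct^{-1/2}.
\]
For $\psi$ in the domain of $\mcl$, we have $|\psi|\le y\|\psi'\|_{L^\infty}$ and $\|\psi'\|_{L^\infty}^2\le2\|\psi'\|\|\psi''\|$. The standard bound $\|\psi''\|\le C\|\mcl\psi\|$ for the harmonic oscillator then gives
\begin{equation}\label{g}
\Big|\int g\psi\Big|\le Ct^{-1/2}\big(\|\psi'\|+\|y\psi\|+\|\psi'\|_{L^\infty}\big)\le Ct^{-1/2}\|\mcl^{1/2}\psi\|^{1/2}\|\mcl\psi\|^{1/2}.
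\end{equation}

Let $\Pi$ be the orthogonal projection onto the modes $j>k$, on which $\mcl-k-1\ge1$. By \eqref{g}, duality and the spectral theorem,
\[
\|e^{-r(\mcl-k-1)}\Pi g(\tau)\|\le Cr^{-3/4}e^{-3r/4}e^{-\tau/2},\qquad r>0 .
\]
The variation of constants formula gives $\|\Pi U\|\le Ce^{-\tau/2}$. For $j\le k$, the coefficients $U_j=\int U\Phi_j$ are bounded and satisfy $U_j'=(k-j)U_j+\rmO(e^{-\tau/2})$. Integrating from $\tau=\infty$, we find $U_j=\rmO(e^{-\tau/2})$ for $j<k$, and $U_k$ converges with the same rate. So $U$ converges with rate $t^{-1/2}$ to a multiple of $\Phi_k$, which is $\Phi_k$ itself by \eqref{U0}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sel}]
By Lemma \ref{l:rate}, Lemma \ref{l:match} applies with $\gamma=\frac12$. For $\xi\ge0$, division by $h$, which is comparable to $1+\xi$, gives \eqref{sel} on $x\ge\sigma(t)$. For $\xi\le0$, multiplication by $e^{-\xi}$ gives \eqref{wakehyp} with $(\gamma,\nu)=(\frac12,\frac13)$, and Proposition \ref{p:wake} gives \eqref{sel} on $ct\le x\le\sigma(t)$. On bounded time intervals, \eqref{sel} follows from \eqref{up}. The final assertion holds because $q_*(\xi)|G_k(\xi_+/\sqrt t)-1|\le C/t$.
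\end{proof}

Estimate \eqref{sel} determines $k$ uniquely, so the index does not depend on the choice of $T$ or $\mck$.

\section{The index --- proof of Theorem \ref{t:index}}\label{s:index}

We return to the variables of Section \ref{s:edge}. By Proposition \ref{p:mode} and \eqref{up}, $\int_0^\infty x|w|\,dx\le Ct\|u\|+o(1)=\rmO(t^{-k})+o(1)$. Thus
\begin{equation}\label{moment}
k(A_0)\ge1\quad\Longrightarrow\quad\int_0^\infty x|w(x,t)|\,dx\to0 .
\end{equation}

\begin{lemma}\label{l:usc}
Let $\mck\subset X\setminus\{0\}$ be compact, with $T$ as in Proposition \ref{p:alg}, and let $A_0\in\mck$ have index $j$. Then there exist $\tau_1$ and a neighborhood of $A_0$ in $\mck$ on which the index is at most $j$ and $(a_0,\dots,a_j)(\tau)\ne0$ for all $\tau\ge\tau_1$.
\end{lemma}
\begin{proof}
For the data $A_0$ we have $\log\|u\|=-(j+1)\tau+\rmO(1)$, so $\liminf N\le j+1$ by \eqref{freq}. Choose a large $\tau_1$ with $N(\tau_1)<j+\frac54$. This inequality persists for nearby data. By \eqref{freq} and Proposition \ref{p:alg}, we have $\sqrt{N(\tau)}\le\sqrt{N(\tau_1)}+Ce^{-\tau_1/2}$ for $\tau\ge\tau_1$, uniformly on $\mck$. If $\tau_1$ is large enough, \eqref{form} therefore gives
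\[
\sum_i(i+1)|a_i|^2\le\Big(j+\frac32\Big)\sum_i|a_i|^2,\qquad\tau\ge\tau_1,
\]
for these data. This excludes $a_0=\dots=a_j=0$, and by Proposition \ref{p:mode} it excludes an index greater than $j$.
\end{proof}

\begin{lemma}\label{l:dense}
Let $k(A_0)\ge1$, and let $\phi\ge0$ be smooth, supported in $[0,1]$, with integral $1$. If $R$ is large, then $A_0+\eta e^{-x}\phi(x-R)$ has index $0$ for all $\eta\in\C$ with $0<|\eta|\le1$.
\end{lemma}
\begin{proof}
Let $\tilde w$ be the solution of \eqref{w} for the perturbed data, and set $d=(\tilde w-w)/\eta$. Constants in this proof are independent of $R\ge1$ and $\eta$. By Lemma \ref{l:kato}, $|\tilde w|\le C$ and $|d|_t\le|d|_{xx}-\frac12V|d|$, where $V$ belongs to the unperturbed solution. We claim that
\begin{equation}\label{J}
\int_0^\infty\!\!\int_0^\infty e^{-x}|d|\,dx\,dt\le C\sqrt R .
\end{equation}

To prove this we construct a supersolution of the adjoint equation. Let $p$, $s(t)$ and $\xi=x-s(t)$ be as in Section \ref{s:sel}, and let $\ell(x)=\min(1,e^{-x})$. For a constant $K\ge2$, set
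\[
\Psi=(1+t^{-1/4})\Psi_0,\qquad\Psi_0=K+\int_{-1}^\xi\chi(r+1)\big[(2+r)^{-1/2}+\ell(r+s(t))\big]dr,
\]
with $\Psi_0=K$ for $\xi\le-1$. At fixed $x$ we have $\partial_t\Psi_0\le3p/t$. We check that, for $t\ge t_0$ with $t_0$ large,
\begin{equation}\label{adj}
\Psi_t+\Psi_{xx}-\tfrac12V\Psi\le-e^{-x}1_{\{x>0\}} .
\end{equation}
Since $s(t)<0$ for large $t$, the right-hand side vanishes for $\xi\le0$. For $\xi<-1$ the inequality is clear. For $-1\le\xi\le0$, Theorem \ref{t:sel} bounds $V$ below by a positive constant, so it suffices to take $K$ large. For $\xi>0$ we have $\Psi_0\ge(2+\xi)^{1/2}$, and so
\[
\Psi_t+\Psi_{xx}+e^{-x}1_{\{x>0\}}\le\frac{6p}t-\frac14t^{-5/4}(2+\xi)^{1/2}-\frac12(2+\xi)^{-3/2}\le\frac{6p}t-\frac14t^{-15/16}\le0 .
\]
The middle inequality follows by distinguishing $2+\xi\le t^{5/8}$ from $2+\xi\ge t^{5/8}$.

By \eqref{adj}, $\frac{d}{dt}\int\Psi|d|\le-\int_0^\infty e^{-x}|d|$ for $t\ge t_0$. Furthermore, $\Psi(x,t_0)\le C(1+x_+)^{1/2}$, and $|d|$ lies below the solution of the heat equation with data $\phi(\cdot-R)$. Hence $\int\Psi|d|\le C\sqrt R$ at $t=t_0$, and $\int|d|\le1$ for $t\le t_0$. This proves \eqref{J}.

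Now $|d_t-d_{xx}|\le Ce^{-2x}|d|$, so $|\frac{d}{dt}\int\zeta d|\le C\int_0^\infty e^{-x}|d|$. Since $\int\zeta d\ge R$ at $t=0$, we obtain $|\int\zeta d|\ge R-C\sqrt R\ge1$ for all $t$, provided $R$ is large. By \eqref{moment}, $\int\zeta w\to0$, so $\int\zeta\tilde w$ does not tend to zero. The perturbed data are therefore nonzero, and they have index $0$ by \eqref{moment}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:index}]
(i) Applying Lemma \ref{l:usc} to a convergent sequence together with its limit proves upper semicontinuity, and hence openness. Density follows from Lemma \ref{l:dense}.

(ii) The function $w_1=\Re(e^{-i\vartheta}w)$ solves $\partial_tw_1=\partial_x^2w_1-Vw_1$, so it is positive for $t>0$. Choose $C_1$ with $V\le C_1e^{-2x}$, and let $\zeta_1''=C_1e^{-2x}\zeta_1$ with $\zeta_1(0)=0$ and $\zeta_1'(0)=1$. Then $0<\zeta_1\le Cx$ on $x>0$, and
\[
\frac d{dt}\int_0^\infty\zeta_1w_1\,dx=w_1(0,t)+\int_0^\infty(C_1e^{-2x}-V)\zeta_1w_1\,dx\ge0 .
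\]
By \eqref{moment}, the index is $0$.

(iii) By (ii) we may assume $k\ge1$. Let $\phi$ be as in Lemma \ref{l:dense}, and let $\mck$ be a sphere of any radius, centered at the origin, in the $(k+1)$-dimensional space
\[
\{\pi\phi:\ \pi\text{ a real polynomial of degree at most }k\}.
\]
For each integer $n\ge1$, the map $A_0\mapsto(a_0,\dots,a_{k-1})|_{\tau=n}$ from $\mck$ to $\R^k$ is odd and continuous. By the Borsuk-Ulam theorem it vanishes at some $A_0^n$. Let $A_0\in\mck$ be a limit point of this sequence, and let $j$ be its index. Lemma \ref{l:usc} rules out $j\le k-1$.

For the reverse inequality we use Sturm's theorem \cite{Angenent,Matano}: the number of sign changes of a bounded real solution of $v_t=v_{xx}+a(x,t)v$ on $\R$, with bounded $a$ and continuous initial data, does not increase in time. Thus $A(\cdot,t)$ changes sign at most $k$ times. By \eqref{sel}, it changes sign at least $j$ times for large $t$. Hence $j=k$.
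\end{proof}

\end{document}
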